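\documentclass[11pt]{article}
\usepackage[a4paper,scale=0.83]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ac}{\mathrm{ac}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ini}{\mathrm{ini}}
\newcommand{\jb}[1]{\langle #1\rangle}
\newcommand{\step}[1]{\par\smallskip\underline{\emph{#1}}:}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{result}[theorem]{Main result}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{section}

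\begin{document}
\title{Stability and speed selection for Slepyan's crack\\ in the square lattice}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a semi-infinite crack that runs through the undamped square lattice under antiplane shear. For every subsonic speed of at least half the speed of sound, we prove that Slepyan's formal steady state is a genuine solution and is nonlinearly asymptotically stable. We also show that, after a small abrupt change of load or toughness, the crack settles on the speed predicted by the dynamic Griffith criterion. The main task is to control the waves emitted by bonds that break too early or too late, in a medium that each breaking event alters for good.
\end{abstract}

{\small\noindent Keywords: \emph{dynamic fracture, lattice waves, asymptotic stability, Wiener--Hopf factorization}\\
MSC (2020): 37K60, 74R10, 74H55, 47A68}

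{\scriptsize\tableofcontents}

\section{Introduction}

Continuum elasticity determines how much energy flows into the tip of a running crack, but not how much the tip needs in order to advance \cite{Fre90}. Lattice models supply this information \cite{Sle81,MG95,Sle02}. The simplest two-dimensional one consists of unit masses on $\Z^2$ which move out of the plane and are joined by unit springs. The \emph{weak bond} between $(m,0)$ and $(m,-1)$ breaks irreversibly when its elongation reaches $2$ in modulus.

The part of the displacement that is even under $n\mapsto-1-n$ never feels the crack. It therefore suffices to study the odd part, which satisfies
\begin{equation}\label{eq:lattice}
\ddot u_{m,n}=\Delta u_{m,n}-2\delta_n^0\,\chi_I(m,t)\,u_{m,0},\qquad m\in\Z,\quad n\ge0 .
\end{equation}
Here $\Delta$ is the graph Laplacian of the half-lattice. The indicators $\chi_I$ and $\chi_B=1-\chi_I$ of the intact and the broken bonds are determined by
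\begin{equation}\label{eq:rule}
\chi_I(m,t)=1\iff t<t_m,\qquad t_m=\text{first time at which }|u_{m,0}|=1 .
\end{equation}

Slepyan \cite{Sle81} computed steady states $U^c_{m,n}(t)=U_n(t-m/c)$ with speed $0<c<1$ by prescribing $t_m=m/c$ and applying the Wiener--Hopf method. For the speeds considered below, the energy consumed per broken bond is
\begin{equation}\label{eq:Gamma}
\Gamma(c)=2\,\frac{\xi_\op}{\xi_\ac},\qquad\text{where}\quad g(\xi_\ac)=1,\quad g(\xi_\op)=3,\quad g(\xi):=\cos\xi+\tfrac12c^2\xi^2
\end{equation}
and $0<\xi_\ac<\xi_\op$. This exceeds the bond energy $2$ because the tip radiates lattice waves. For unsteady cracks, the continuum theory of Kostrov and Eshelby \cite{Kos66,Esh69} predicts the \emph{dynamic Griffith criterion}
\begin{equation}\label{eq:Griffith}
\mathcal G_{\rm rest}=\mathcal F(c),\qquad \mathcal F(c):=\sqrt{\frac{1+c}{1-c}}\;\Gamma(c),
\end{equation}
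where $\mathcal G_{\rm rest}$ is the energy release rate that the crack would have if it suddenly stopped.

Three questions arise. Does the formal steady state obey the rule \eqref{eq:rule}? Is it stable? And does an unsteady lattice crack follow \eqref{eq:Griffith}? The closest earlier work is by Marder and Gross \cite{MG95}. They found that many of the formal steady states violate the breaking rule, and they studied the linear stability of the others, for lattices with damping, by perturbing the breaking times. Numerical stability results for viscoelastic lattices are given in \cite{KL01}. Rigorous results are available for static lattice cracks \cite{BHO19} and for the existence of travelling phase boundaries in chains \cite{SZ09,HMSZ13}. We are not aware of a proof that answers any of the three questions for \eqref{eq:lattice}--\eqref{eq:rule}. In this paper we answer the first two for all $1/2\le c<1$, and the third for a small jump in the load.

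\subsection{Overview of the key mechanisms}

Our strategy comes from the work of Helmers and Herrmann \cite{HH18} on phase interfaces in a forward-backward diffusion lattice; see also \cite{HH13}. They show that the microscopic transitions occur one after another. They then split the solution into the linear evolution of the data, a superposition of shifted copies of one universal \emph{impact profile}, and a summable remainder. These last two parts are their \emph{essential} and \emph{negligible fluctuations}. The estimates close because earlier transitions act on later ones through a kernel that decays like $t^{-3/2}$. We obtain the same structure for the crack, but three obstacles have to be overcome.

First, a breaking bond changes the linear operator, so no fixed Green's function is available. We take as impact profile the response of the steadily cracking lattice to an impulse at its tip. A factorization in space-time then gives an exact superposition formula and a closed equation near the tip. The factorization splits the kernel of a logarithm, as in the fluctuation theory of random walks \cite{Spi56}, and the kernel of the closed equation is a lattice version of a dynamic weight function \cite{WM95}.

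Second, the waiting times between events are long in \cite{HH18}, which makes the interaction weak. Here they are of order one, and we have to invert the linearized interaction. This turns out to be an elementary comparison of two dispersion curves.

Third, there is no comparison principle, and the radiated waves might add up and break bonds far from the tip. We exclude this by a uniform bound for coherent sums of impact profiles.

\subsection{Main results and plan of paper}

We start at time $t=\frac12$ with exactly the bonds $m\le0$ broken. We write $\nabla u$ for the elongations of the bonds inside the half-lattice and consider solutions for which $\dot u$ and $\nabla u$ are bounded on bounded time intervals. With $\jb x:=1+|x|$, perturbations are measured by
\[
\|w\|_\ini:=\sum_{m,n}\jb{(m,n)}^N\big(|w_{m,n}(\tfrac12)|+|\dot w_{m,n}(\tfrac12)|\big),
\]
where $N$ is the absolute constant from Lemma \ref{lem:local}.

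\begin{result}[Existence and asymptotic stability]\label{res:A}
Let $1/2\le c<1$. Slepyan's steady state $U^c$, see \eqref{eq:U}, solves \eqref{eq:lattice}--\eqref{eq:rule}. Moreover, there are $\eps_0,C>0$ such that the solution $u$ with $\eps:=\|u-U^c\|_\ini\le\eps_0$ exists for all times and has the following properties.
\begin{enumerate}
\item The bonds $j=1,2,\dots$ break one after another. With $t_0:=0$ and some $|\tau_\infty|\le C\eps$ we have
\begin{equation}\label{eq:times}
|t_j-t_{j-1}-1/c|\le C\eps j^{-3/2},\qquad |t_j-j/c-\tau_\infty|\le C\eps j^{-1/2}.
\end{equation}
\item We have $|\nabla(u-U^c)|\le C\eps$ everywhere and at all times, and $|u_{m,0}-U^c_{m,0}|\le C\eps$ for $t\le t_m$.
\item For each $n$ we have $u_{j,n}(t_j+s)\to U_n(s)$ as $j\to\infty$, locally uniformly in $s$.
\end{enumerate}
\end{result}

By the second assertion, the result persists if all other bonds can break too, provided that their threshold exceeds the finite number $\sup|\nabla U^c|$.

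\begin{result}[Speed selection by the Griffith criterion]\label{res:B}
The function $\mathcal F$ has a positive derivative on $[1/2,1)$. Let $1/2<c_0<1$ and $\eps>0$, and suppose that $|\alpha-1|$ and $\|u-\alpha U^{c_0}\|_\ini$ are sufficiently small. Then the bonds break one after another, and \eqref{eq:times} holds with the speed $c$ given by
\begin{equation}\label{eq:select}
\mathcal F(c)=\alpha^2\mathcal F(c_0).
\end{equation}
\end{result}

Multiplying the data by $\alpha$ multiplies $\mathcal G_{\rm rest}$ by $\alpha^2$, so \eqref{eq:select} is the prediction of \eqref{eq:Griffith}. Equivalently, the crack $U^{c_0}$ enters a region in which the breaking threshold is divided by $\alpha$. The tip adopts its new speed with only a bounded offset, in agreement with Eshelby's conclusion that it has no inertia. We do not treat speeds below $1/2$ or loads that keep varying.

In \S\ref{sec:lin} we construct the impact profile and prove the linear estimates. In \S\ref{sec:steady} we show that the steady crack obeys the breaking rule and is spectrally stable. The nonlinear analysis is carried out in \S\ref{sec:fluct}, and both main results are deduced in \S\ref{sec:just}.

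\section{Properties of the linear lattice dynamics}\label{sec:lin}

\begin{notation}[Moving frame and constants]
We fix $1/2\le c<1$ and set $z:=1/c\in(1,2]$. Generic constants $C$ depend only on $c$ and are locally uniform in $c$. On $\Z\times\R$ we use the coordinate $\eta:=t-mz$. We denote by $\chi_+$ and $\chi_-$ the indicators of $\{\eta<0\}$ and $\{\eta>0\}$, the regions ahead of and behind the steady tip. For a lattice field $w$ we write $w_n(m,t):=w_{m,n}(t)$.
\end{notation}

\subsection{Factorization and impact profile}

For prescribed times $t_m$, equation \eqref{eq:lattice} is a linear ODE whose right hand side is bounded on exponentially weighted spaces. Solutions with data at the origin are therefore $O(e^{Ct-|m|-n})$. Breaking a bond can only lower the energy, so a solution $w$ with an additional force $f$ satisfies
\begin{equation}\label{eq:energy}
\mathcal E(t)^{1/2}\le\mathcal E(s)^{1/2}+\int_s^t\|f\|_{\ell^2},\qquad \mathcal E:=\|\dot w\|_{\ell^2}^2+\|\nabla w\|_{\ell^2}^2+2\|\chi_Iw_0\|_{\ell^2}^2 .
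\end{equation}
The \emph{linear problem} is \eqref{eq:lattice} with $\chi_I=\chi_+$. The \emph{impact profile} $G$ is its solution that vanishes for $t\le0$ and starts with $\dot G_{m,n}(0+)=2\delta_m^0\delta_n^0$.

We call a function $F$ on $\Z\times\R$ a \emph{causal kernel} if it vanishes for $t<0$ and $e^{-\la t}F$ is integrable for all $\la>0$. Together with the unit $\id$, these kernels form a convolution algebra. We use the same letter for a kernel and for its symbol $\sum_m\int Fe^{-ikm-pt}\dd t$, where $\Re p>0$. Define
\[
H:=p^2+4\sin^2\tfrac k2,\qquad \mu+\mu^{-1}=2+H,\quad|\mu|<1,\qquad L:=\frac{1-\mu}{1+\mu}=\sqrt{\frac H{H+4}},\qquad\gamma_n:=\frac{\mu^{n+1}}{1+\mu}.
\]
Suppose that $w$ vanishes for $t<0$, grows polynomially in $\ell^2$, and solves $\ddot w=\Delta w-2\delta_n^0\sigma+f$. Transforming the equation for row $n$, multiplying by $\gamma_n$ and summing over $n$ gives
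\begin{equation}\label{eq:bdry}
L*(w_0-\sigma)+\sigma=\sum_{n\ge0}\gamma_n*f_n .
\end{equation}
If $f$ acts on row $0$ only, we also have $w_n=\mu^n*w_0$.

The Laplace transform of $(\cos at-\cos bt)/t$ is $\frac12\ln\frac{p^2+b^2}{p^2+a^2}$. Hence $\ln L$ is the symbol of the causal kernel
\begin{equation}\label{eq:ell}
\ell(m,t):=\frac1{\pi t}\int_0^\pi\Big(\cos\big(2m\kappa-2t\omega_\op(\kappa)\big)-\cos\big(2m\kappa-2t\omega_\ac(\kappa)\big)\Big)\dd\kappa,\qquad t>0,
\end{equation}
where $\omega_\ac(\kappa):=\sin\kappa$ and $\omega_\op(\kappa):=\sqrt{1+\sin^2\kappa}$. With $v_*:=\sqrt2-1$ we have $2\omega_\op=|v_*^{-1}-v_*e^{2i\kappa}|$ and thus
\begin{equation}\label{eq:vstar}
|\omega_\op(\kappa)-\omega_\op(\kappa')|\le v_*|\sin(\kappa-\kappa')|,\qquad zv_*<1 .
\end{equation}
We define $L_\pm:=\exp(\chi_\pm\ell)$ by the convolution power series. Then $L=L_+*L_-$. The kernels $L_+^{\pm1}-\id$ are supported in $\eta\le0$, and the kernels $L_-^{\pm1}-\id$ in $\eta\ge0$. For the linear problem with force $f$, equation \eqref{eq:bdry} becomes
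\begin{equation}\label{eq:WH}
L_-*(\chi_-w_0)+L_+^{-1}*(\chi_+w_0)=L_+^{-1}*\sum_{n\geq0}\gamma_n*f_n .
\end{equation}

\begin{lemma}[Impact profile and weight function]\label{lem:GK}
We have $G_n=\mu^n*(L_-^{-1}-L_+)$ and $|G|\le Ct$. The kernel $K:=L_--L_+^{-1}$ is bounded.
\end{lemma}

\begin{proof}
Since $2\gamma_0=\id-L$, equation \eqref{eq:WH} for $G$ reads $L_-*(\id+\chi_-G_0)=L_+^{-1}*(\id-\chi_+G_0)$. Comparing supports, both sides equal $\id$, which proves the formula. The bound for $G$ follows from \eqref{eq:energy}.

Now let $f$ be a continuous, compactly supported force on row $0$. Evaluating \eqref{eq:WH} at $\eta=0$ gives $w_0(j,jz)=-\frac12(K*f)(j,jz)$. By \eqref{eq:energy} the left hand side is at most $\|f\|_{L^1}$ in modulus. As $f$ and $j$ are arbitrary, $K$ is bounded.
\end{proof}

\subsection{Decay along the crack path}

Let $\calA$ be the space of sequences $(x_m)_{m\ge0}$ with finite norm $\sup_{l\ge0}\jb l^{3/2}|\sum_{m\ge l}x_m|$. It is a convolution algebra, because the tails $(Tx)_l:=\sum_{m>l}x_m$ satisfy $T(x*y)=(\sum_my_m)\,Tx+x*Ty$. We set
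\[
a_0:=0,\qquad a_m:=\ell(m,mz),\qquad K_m(\eta):=K(m,mz+\eta),\qquad M_*:=\max_{0\le\kappa\le\pi}(z\sin\kappa-\kappa)\in(0,z-1].
\]

\begin{lemma}[Kernel estimates]\label{lem:decay}
We have
\begin{equation}\label{eq:decay}
|G_0(m,t)|+|K(m,t)|\le C\jb\eta^{10}\jb t^{-3/2}.
\end{equation}
Moreover, $a\in\calA$ and $\|K_\cdot(\eta)-a\|_\calA\le C|\eta|$ for $|\eta|\le\frac12$.
\end{lemma}

\begin{proof}
\step{Estimates for $\ell$} For $m/t$ near $c$, the first term in \eqref{eq:ell} has no stationary point by \eqref{eq:vstar} and decays rapidly. The second is $-J_{2m}(2t)/t$, and the stationary points of the Bessel integral are nondegenerate. For the other directions we use $|\ell|\le C\jb t^{-1}$. This gives $|\ell|\le C\jb\eta^{1/2}\jb t^{-3/2}$.

For $|\eta|\le\frac12$, stationary phase shows that both $\ell$ and $\partial_t\ell$ have the form $m^{-3/2}\Re(A(\eta)e^{2imM_*})+O(m^{-5/2})$ with bounded $A$. Since $0<2M_*\le2$, summation by parts shows that $\eta\mapsto(\ell(m,mz+\eta))_m$ is Lipschitz with values in $\calA$. In the coordinates $(m,\eta)$, the $r$-th convolution power of $\chi_\pm\ell$ therefore has $\calA$-norm at most $C^r|\eta|^{r-1}/(r-1)!$. This proves the second claim.

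\step{Wide strips} Let $F$ be one of the four kernels $L_+^{\pm1}-\id$, $L_-^{\pm1}-\id$, so that $\id+F=\exp\ell'$ with $|\ell'|\le|\ell|$. Lemma \ref{lem:GK} gives $|F|\le C\jb t$. Multiplication by $t$ is a derivation, so $tF=(t\ell')*(\id+F)$. Both factors live on the same side of $\eta=0$. Hence, for $R\ge1$, the function $y(t):=\sum_{m:|\eta|\le R}|F(m,t)|$ satisfies
\begin{equation}\label{eq:renew}
t\,y(t)\le CR^{3/2}\Big(\jb t^{-1/2}+\int_0^t\jb{t-s}^{-1/2}y(s)\dd s\Big).
\end{equation}
The power series shows that $y$ is integrable, and \eqref{eq:renew} yields $\int_S^\infty y\le CR^{3/2}S^{-1/2}(1+\|y\|_1)$. Taking for $S$ a large multiple of $R^3$ we get $\|y\|_1\le1+2\int_0^Sy\le CR^7$. Now \eqref{eq:renew} gives $ty\le CR^{17/2}$. Inserting both bounds into \eqref{eq:renew} and splitting the integral at $t/2$, we find $y\le CR^{10}t^{-3/2}$ for $t\ge1$.
\end{proof}

\begin{lemma}[Response to localized perturbations]\label{lem:local}
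There is an integer $N$ with the following property. Let $w$ solve the linear problem for $t\ge\frac12$ with a force $f$ on row $0$, and put $\eps:=\|w\|_\ini+\|\jb{(m,t)}^{14}f\|_{L^1}$. Then
\[
|\nabla w|+|\chi_+w_0|\le C\eps\qquad\text{and}\qquad|w_0|\le C_R\,\eps\jb t^{-3/2}\quad\text{for }|\eta|\le R .
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:energy}. For the second we extend $w$ by zero, regard the initial data as a force at $t=\frac12$, and denote the right hand side of \eqref{eq:WH} by $q$. Then $w_0=L_-^{-1}*(\chi_-q)+L_+*(\chi_+q)$, so by \eqref{eq:decay} it suffices to bound $q$ in the same way. The force $f$ contributes $-\frac12K*f$, which is covered by \eqref{eq:decay}.

The data in row $n$ enter through the symbols $\gamma_n$ and $p\gamma_n$. We claim that each of these has the form $A+LA'$ with causal kernels $A$, $A'$ bounded by $C\jb n^{N-14}\jb{(m,t)}^{-14}$. Since $L_+^{-1}*(A+L*A')=L_+^{-1}*A+L_-*A'$, the lemma then follows from \eqref{eq:decay}.

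From $\gamma_{-1}=(1+L)/2$, $\gamma_0=(1-L)/2$ and $\gamma_{n+1}=(2+H)\gamma_n-\gamma_{n-1}$ we get $\gamma_n=P_n(H)+Q_n(H)L$ with polynomials $P_n,Q_n$. Let $\tilde Q_n$ be the remainder of $Q_n$ modulo $H^{15}(H+4)^{15}$, and set
\[
A_n':=\Big(1-\frac{H^{15}(H+4)^{15}}{(p+1)^{60}}\Big)^{62}\tilde Q_n(H),\qquad A_n:=\gamma_n-LA_n' .
\]
The symbol $A_n'$ is smooth on $\Re p\ge0$ and $O(p^{-4})$ at infinity. The symbol $A_n$ is smooth there except at $H=0$ and $H=-4$. Near these values, $\gamma_n$ and $\sqrt{H+4}\,\gamma_n$ are analytic in $\sqrt H$ and $\sqrt{H+4}$, respectively. Since $|\mu|\le1$, their derivatives of any fixed order grow polynomially in $n$, and hence so do the coefficients of $\tilde Q_n$.

By construction, the expansions of $A_n$ at $H=0$ and $H=-4$ contain no half-integer power below $29/2$. By Taylor's theorem, $A_n$ is thus of class $C^{14}$ on $\Re p\ge0$, with bounds that are polynomial in $n$. All derivatives up to order $14$ of $A_n$, $A_n'$, $pA_n$, $pA_n'$ are $O(p^{-2})$, once we subtract from $pA_0$ the symbol $(p+1)^{-1}$ of $\delta_m^0e^{-t}$. Fourier inversion and the Paley--Wiener theorem prove the claim.
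\end{proof}

\subsection{Coherent sums of impact profiles}

To sum along the crack path we restrict all symbols to $k=-\nu z$, $p=\la+i\nu$ and regard them as functions of $(\nu,\la)$. With $\Phi:=L_-^{-1}-L_+=L_+(L^{-1}-1)$, Fourier inversion in $\eta$ gives
\begin{equation}\label{eq:W}
W_n(\eta,\la):=\sum_mG_n(m,mz+\eta)e^{-\la(mz+\eta)}=\frac1{2\pi}\int_\R\mu^n\Phi\,e^{i\nu\eta}\dd\nu,\qquad\Re\la>0 .
\end{equation}
At $\la=0$ we have $H=2-2g(\nu z)$. Since $c^2>1/(2\pi)$, the function $g$ has exactly one positive critical point, a minimum. Thus $\xi_\ac$ and $\xi_\op$ in \eqref{eq:Gamma} are well defined, and $g'>0$ at both.

For small $\la$, the zeros of $H$ near the real axis are therefore
\[
\nu_0=-\frac{i\la}{z-1}+O(\la^2),\qquad\nu_1=\frac{i\la}{z+1}+O(\la^2),\qquad\nu_{2,3}=\pm c\xi_\ac+O(\la),
\]
and those of $H+4$ are $\nu_{4,5}=\pm c\xi_\op+O(\la)$. They are simple zeros of $\la+i\nu\pm2i\sin(\nu z/2)$ or of $H+4$. Hence they are analytic in $\la$, and real for imaginary $\la$. For $l\ge2$ we compute $\nu_l'(0)=ic\nu_l/g'(\nu_lz)$. Consequently, for $\Re\la>0$ only $\nu_0$ lies in the lower half-plane.

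\begin{lemma}[The factors for small $\la$]\label{lem:factors}
For small $\la$ with $\Re\la>0$ we have
\begin{equation}\label{eq:factors}
L_+=\Big(\frac{\nu-\nu_0}{\nu+i}\Big)^{1/2}e^{r_+},\qquad L_-=\Big(\frac{(\nu-\nu_1)(\nu-\nu_2)(\nu-\nu_3)}{(\nu-i)(\nu-\nu_4)(\nu-\nu_5)}\Big)^{1/2}e^{r_-}.
\end{equation}
Here $r_\pm$ are bounded and analytic for $\nu$ in a strip around $\R$ and $\la$ in a disc around $0$. They depend continuously on $c$, and $e^{2r_+(0,0)}=\frac14\sqrt{z^2-1}\,\Gamma(c)$.
\end{lemma}

\begin{proof}
Divide $L^2$ by the two rational functions in \eqref{eq:factors}. The quotient is analytic and free of zeros in a strip, and it equals $1+O(1/\nu)$. Its winding number vanishes because $\Re L>0$ for $\Re\la>0$. It can thus be written as $e^{2r}$ with $r=O(1/\nu)$. Cauchy integrals along the edges of the strip give $r=r_++r_-$, with $r_+$ and $r_-$ in the Hardy spaces of the upper and the lower half-plane. The splitting $\ell=\chi_+\ell+\chi_-\ell$ is of the same kind, so uniqueness gives \eqref{eq:factors}.

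At $\la=0$ the function $r$ is real and even, and $e^{2r(0)}=\frac14(z^2-1)\xi_\op^2/\xi_\ac^2$. The last claim follows from $2r_+(0)=r(0)$.
\end{proof}

In particular, $|\Phi|\le C\jb\nu^{-2}(1+\sum_{l=1}^3|\nu-\nu_l|^{-1/2})$. So $W_n$ is uniformly bounded and extends continuously to $\la=i\phi$ with $|\phi|\le\phi_0$, where $\phi_0$ is small.

We call $h_j=\sum_{l\le j}\varphi_l$ a \emph{smooth step} if $\varphi$ is real and rapidly decaying, $\sum_l\varphi_l=1$, and $\sum_l\varphi_le^{-i\phi lz}$ is supported in $|\phi|<\phi_0$ modulo its period. For such a step we define
\[
P_h(m,\eta):=\sum_j(1-h_j)\,G_0\big(m-j,(m-j)z+\eta\big).
\]

\begin{lemma}[Coherent sums]\label{lem:sums}
The following estimates hold.
\begin{enumerate}
\item The sums $\sum_{m\le M}\nabla G_n(m,mz+\eta)$ are bounded uniformly in $M$, $n$ and $\eta$. The same is true for $\sum_{m\le M}G_0(m,mz+\eta)$ with $\eta\le1$.
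\item There is $d_*>0$ such that $P_h(m,\eta)$ decays faster than any power of $m$ in the cone $m\ge0$, $|\eta|\le d_*m+1$.
\item For $\eta<0$ and all $m$ we have $|P_h(m,\eta)|\le C\jb\eta^{-5/4}$.
\end{enumerate}
The constants in the last two items depend on $h$ only through the decay bounds for $\varphi$.
\end{lemma}

\begin{proof}
Put $x_m:=G_n(m,mz+\eta)$. By \eqref{eq:W} there is a smooth cutoff $\psi$ such that
\begin{equation}\label{eq:smooth}
(\varphi*x)_m=\int\psi(\phi)\,e^{i\phi(mz+\eta)}\,W_n(\eta,i\phi)\dd\phi .
\end{equation}
Summing over $m$ produces a Dirichlet kernel. As in Dini's test, the sum of $\varphi*x$ over any finite interval is therefore bounded by
\begin{equation}\label{eq:Dini}
C|W_n(\eta,0)|+C\int_{|\phi|\le\phi_0}\frac{|W_n(\eta,i\phi)-W_n(\eta,0)|}{|\phi|}\dd\phi .
\end{equation}

\step{Uniform bound} Let $\rho\ge C|\phi|$ be small. The $\rho$-neighborhoods of the points $\nu_l(0)$ contribute $O(\rho^{1/2})$ to the integral in \eqref{eq:W}. Outside them we have $|\partial_\phi(\mu^n\Phi)|\le C\jb n\rho^{-2}\jb\nu^{-2}$. The choice $\rho=|\phi|^{2/5}$ gives
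\[
|W_n(\eta,i\phi)-W_n(\eta,0)|\le C\jb n|\phi|^{1/5}.
\]
Outside the neighborhoods we also have $|\mu|\le1-\rho/C$, except on two intervals on which $-4<H<0$. There $\mu=e^{i\vartheta}$ with $2\cos\vartheta=2+H$. The phase $\vartheta$ is analytic in $\nu$, and $|\partial_\nu^2\vartheta|\to\infty$ as $H$ approaches $0$ or $-4$. For small $\phi_0$, the intervals thus split into boundedly many pieces, on each of which a derivative of some order between $2$ and a fixed $d$ is bounded away from zero.

Van der Corput's lemma \cite[Ch.~VIII, \S1.2]{Ste93} bounds the contribution of these intervals by $C\rho^{-2}n^{-1/d}$, uniformly in $\eta$. Taking $\rho=n^{-1/(4d)}+C|\phi|$ for large $n$, we get
\[
|W_n(\eta,i\phi)|\le C\big(\jb n^{-1/(8d)}+|\phi|^{1/2}\big).
\]
Using the first estimate for $|\phi|\le\jb n^{-5}$ and the second otherwise, we see that \eqref{eq:Dini} is uniformly bounded.

Now let $y$ be one of the sequences summed in item 1. It is a sequence of the type $x$ or a difference of two shifted ones, so $\varphi*y$ has bounded partial sums. Moreover, $y$ is bounded by \eqref{eq:energy}. Since $\id-\varphi$ is the difference sequence of a summable sequence, $y-\varphi*y$ has bounded partial sums as well.

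\step{Decay in the cone} For bounded $\nu$ we treat $L_-^{-1}$ and $L_+$ separately. A partition of unity splits them into pieces $(\nu-\nu_l)^{\pm1/2}$ times a smooth function, and in each piece we shift $\nu$ by $\nu_l$. Thus $W_0$ is a finite sum of terms $e^{i\nu_l(i\phi)\eta}A(\eta,\phi)$, where all $\phi$-derivatives of $A$ are bounded uniformly in $\eta$. Large $\nu$ contribute such an amplitude without a phase.

In a sufficiently narrow cone, the total phase in \eqref{eq:smooth} has $\phi$-derivative at least $m/2$ for large $m$. Hence $\varphi*x$ decays rapidly there. By \eqref{eq:decay} we have $P_h(m,\eta)=\sum_{m'>m}(\varphi*x)_{m'}$, and item 2 follows.

\step{Decay ahead of the tip} For $n=0$ and $\eta<0$ we push the contour in \eqref{eq:W} down to the lower edge of a strip. The only obstacle is a vertical cut below $\nu_0$, across which $\Phi$ jumps by $(\nu-\nu_0)^{1/2}$ times an analytic function. This gives $|W_0|\le C\jb\eta^{-3/2}$ and $|\partial_\phi W_0|\le C\jb\eta^{-1/2}$. Hence \eqref{eq:Dini} is at most $C\jb\eta^{-3/2}\ln(2+|\eta|)$.
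\end{proof}

\section{Properties of the steady crack}\label{sec:steady}

\subsection{Existence and the breaking rule}

In our notation, Slepyan's solution is $U^c_{m,n}(t)=U_n(t-mz)$ with
\begin{equation}\label{eq:U}
U_n(\eta):=1+\frac1{2\pi}\int_\R\frac{\mu^ne^{i\nu\eta}-1}{i\nu}\,\Phi\dd\nu\qquad\text{at }\la=0+ .
\end{equation}
The integral converges absolutely because $|1-\mu|\le C|\nu|$.

\begin{proposition}[The steady crack is a solution]\label{pro:steady}
The field $U^c$ has bounded velocities and elongations and solves \eqref{eq:lattice} with $t_m=mz$. It satisfies $U_0(0)=1$, $U_0(-\infty)=0$, and
\begin{equation}\label{eq:UWH}
L_-*(\chi_-U_0)=\chi_-,\qquad L_+^{-1}*(\chi_+U_0)=\chi_+ .
\end{equation}
It also obeys \eqref{eq:rule}, because
\begin{equation}\label{eq:adm}
U_0'(0)\ge1/C\qquad\text{and}\qquad0<U_0(\eta)\le1-\min\{|\eta|,1\}/C\quad\text{for }\eta<0 .
\end{equation}
\end{proposition}

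\begin{proof}
\step{Equation of motion} The velocities and elongations are Fourier integrals with amplitudes bounded by $C|\Phi|$. They are hence bounded, and in each row they vanish as $|\eta|\to\infty$. We have $U_n'=W_n(\cdot,0)$, so $U_0'(\eta)=\sum_mG_0(m,mz+\eta)$ by \eqref{eq:decay}. Integration gives $U_0=L_-^{-1}*\chi_-+L_+*\chi_+$, which is \eqref{eq:UWH}.

Summing the equation for $G$ as in \eqref{eq:W} and letting $\la\to0$ shows that $U^c$ satisfies the time derivative of \eqref{eq:lattice}. Here the impulse accounts for the jump of $2\chi_+U_0$. The defect in \eqref{eq:lattice} is therefore constant in each row, and the limit $\eta\to+\infty$ shows that it vanishes. The limit $\eta\to-\infty$ in row $0$ then gives $U_0(-\infty)=0$.

\step{A renewal identity} Let $\bar\ell(s):=\sum_m\ell(m,mz-s)$ and $y(s):=U_0(-s)$. On the half-line $s>0$ we have $y=1*\exp\bar\ell$. Since multiplication by $s$ is a derivation,
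\begin{equation}\label{eq:ren}
s\,y(s)=\int_0^s\beta(s')\,y(s-s')\dd s',\qquad\beta(s):=1+s\bar\ell(s).
\end{equation}
We show below that $0<\beta(s)\le1-\min\{s,1\}/C$. This implies $y'(0)=\bar\ell(0)\le-1/C$. By \eqref{eq:ren} there can then be no first $s>0$ with $y(s)\in\{0,1\}$. Hence $0<y(s)\le s^{-1}\int_0^s\beta$, which is \eqref{eq:adm}.

\step{Complex roots} We locate the points $\xi=X+iY$ with $Y>0$ and $1\le g(\xi)\le3$. On the imaginary axis $g$ increases from $1$, and $g(iB)=3$ for some $1.76<B<4$.

For $X>0$, the condition $\Im g=0$ reads $Y^{-1}\sinh Y=c^2X/\sin X$. It defines one graph over each interval $(2j\pi,(2j+1)\pi)$ with $j\ge1$, and one more that starts at the real minimum of $g$. On these graphs $\Re g'=c^2X(1-Y\coth Y)\ne0$, so $g$ is monotone along each of them. It tends to $-\infty$ at the right end, so $g<1$ on the additional graph.

At $X_j:=(2j+\frac12)\pi$ we have $Y^4\le120X_j$, hence $Y^2\le X_j^2/2$ and $g\ge c^2X_j^2/4>3$. Thus the $j$-th graph contains exactly one arc with $1\le g\le3$, and $|\xi|\ge X_j$ on it. We denote its endpoints by $\xi_j^{(1)}$ and $\xi_j^{(3)}$.

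On this arc $\cosh Y\ge|\cos\xi|\ge\frac12c^2|\xi|^2-g>4.7$. It follows that $Y>2$ and $|\sin\xi|\ge|\cos\xi|-\frac19$. Therefore
\[
|g'|\ge|\sin\xi|-c^2|\xi|\ge d_j-g,\qquad d_j:=\tfrac18X_j(X_j-2)-\tfrac19 .
\]
Since $d_1>5.6$ and $d_j-3\ge\frac92j^2$ for $j\ge2$, the total length of the arcs is at most
\[
\ln\frac{4.6}{2.6}+\frac49\Big(\frac{\pi^2}6-1\Big)<0.86 .
\]

\step{Bounds for $\beta$} Fourier inversion as in \eqref{eq:W} and an integration by parts give
\[
s\bar\ell(s)=\lim_{\la\to0+}\frac1{2\pi i}\int_\R(\partial_\nu\ln L)\,e^{-i\nu s}\dd\nu .
\]
We lower the contour slightly, which picks up the pole $\nu_0$, let $\la\to0$, and substitute $\xi=-\nu z$. We then apply the residue theorem on the rectangles $|X|,Y\le2\pi M$, on whose upper and lateral sides the integrand is $O(M^{-2})$. With $x:=cs$ the result is
\[
2\beta(s)=1+e^{-Bx}+2\Re\sum_{j\ge1}\Big(e^{ix\xi_j^{(3)}}-e^{ix\xi_j^{(1)}}\Big).
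\]
The last term is at most $1.72\,xe^{-2x}$ in modulus. Since $xe^{-2x}\le xe^{-Bx/2}\le(1-e^{-Bx})/B$ and $B>1.76$, the required bounds for $\beta$ follow.
\end{proof}

\subsection{Spectral stability}

The linearized equation for the waiting times will be a convolution with $b_l:=\sum_{m>l}a_m$, $l\ge0$.

\begin{proposition}[Invertibility of the interaction]\label{pro:spec}
The sequence $b$ has a convolution inverse $\tilde b$ on $l\ge0$ with $|\tilde b_l|\le C\jb l^{-3/2}$. Moreover, $\mathcal F'(c)>0$.
\end{proposition}

\begin{proof}
Let $\phi=2M\in(0,\pi)$. For $|\psi|\le\pi$, the series $\sum_{m\geq1}m^{-1}\cos m\psi\sin m\phi$ converges boundedly, and almost everywhere to $\frac\pi2\chi_{\{|\psi|<\phi\}}-\frac\phi2$. Thus \eqref{eq:ell} gives
\[
S(\phi):=\sum_{m\ge1}a_m\sin m\phi=\frac{n_\op(M)-n_\ac(M)}{2z},
\]
where $n_\bullet(M)$ is the measure of $\{\kappa\in[0,\pi]:\operatorname{dist}(\kappa-z\omega_\bullet(\kappa),\pi\Z)<M\}$. We claim that $n_\ac>n_\op$ on $(0,\pi/2)$ and $n_\ac'(0)>n_\op'(0)$.

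By \eqref{eq:vstar}, the equations $\kappa_\pm-z\omega_\op(\kappa_\pm)=\pm M$ have unique real solutions, and
\begin{equation}\label{eq:nop}
n_\op=\kappa_+-\kappa_-=2M+z\big(\omega_\op(\kappa_+)-\omega_\op(\kappa_-)\big)\le2M+zv_*\sin n_\op .
\end{equation}
The function $\kappa-z\sin\kappa$ first decreases from $0$ to $-M_*$ and then increases to $\pi$.

\step{The case $M\ge M_*$} Here $n_\ac=\kappa_1+\kappa_2<\pi$ with $\kappa_1+z\sin\kappa_1=M=\kappa_2-z\sin\kappa_2$. For $s:=n_\ac/2$ and $d:=(\kappa_2-\kappa_1)/2\in(0,s)$ this means
\[
d=z\sin s\cos d,\qquad n_\ac=2M+2z\cos s\sin d .
\]
If $\sin d\le v_*\sin s$, then $\cos^2d\ge1-v_*^2=2v_*$, and we reach the contradiction $\sin s\le\sin d/\cos^2d\le\frac12\sin s$. Hence $n_\ac>2M+zv_*\sin n_\ac$. Since $x-zv_*\sin x$ is increasing, \eqref{eq:nop} gives $n_\ac>n_\op$.

\step{The case $M<M_*$} Now $n_\ac'(M)$ is a sum of four terms $|1-z\cos\kappa|^{-1}$. The one from the decreasing branch is at least $1/(z-1)$. The other three are at least $1/(z+1)$, and one of them exceeds this value by a fixed amount.

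For $z\le\frac54$ we thus have $n_\ac\ge\frac{16}3M$, while \eqref{eq:nop} gives $n_\op\le5M$. For $\frac54\le z\le2$ we have $n_\ac\ge(2+1/C)M$, and we show that $n_\op\le2M$. Indeed, $\kappa_-\ge z-M>1$ and
\[
\kappa_++\kappa_-=z\big(\omega_\op(\kappa_+)+\omega_\op(\kappa_-)\big)\le4\sqrt2<2\pi .
\]
If this sum were less than $\pi$, both $\kappa_\pm$ would lie in $(1,\pi-1)$, where $\omega_\op>1.3$, and the sum would exceed $3.25$. So it lies in $[\pi,2\pi]$. This implies $\sin^2\kappa_+\le\sin^2\kappa_-$, and \eqref{eq:nop} gives $n_\op\le2M$.

\step{Inversion} The function $D(x):=\sum_lb_lx^l=\sum_ma_m(1-x^m)/(1-x)$ is continuous on the closed unit disc. By the claim,
\[
\Re\big(e^{i\phi/2}D(e^{i\phi})\big)=\frac{S(\phi)}{2\sin(\phi/2)}<0\qquad\text{for }|\phi|<\pi,
\]
including $\phi=0$. Furthermore, $D(-1)=\sum_{m\text{ odd}}a_m$ is the limit of $\frac2\pi\int_0^\pi S(\phi)\Im\frac{re^{i\phi}}{1-r^2e^{2i\phi}}\dd\phi$ as $r\uparrow1$. The kernel is positive and tends to $1/(2\sin\phi)$, so $D(-1)<0$ by Fatou's lemma. Thus $D$ omits $[0,\infty)$ on the unit circle and has no zero in the closed disc.

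Wiener's lemma provides an inverse $\tilde b\in\ell^1$. Its norm is locally uniform in $c$ because $b$ depends continuously on $c$ in $\ell^1$. Differentiating $1/D$ gives $l\tilde b=-(lb)*\tilde b*\tilde b$, where $|lb_l|\le C\jb l^{-1/2}$. This shows first that $\tilde b$, and hence $\tilde b*\tilde b$, is $O(1/l)$, and then that $l\tilde b_l=O(l^{-1/2})$.

\step{Monotonicity of $\mathcal F$} The numbers $\xi_\bullet/2$ solve $\kappa=z\omega_\bullet(\kappa)$, so $z\partial_z\ln\xi_\bullet=(1-z\omega_\bullet'(\xi_\bullet/2))^{-1}$. Hence
\[
-2z\,\partial_z\ln\mathcal F=\frac1{z-1}+\frac1{z+1}+2z\,\partial_z\ln\frac{\xi_\ac}{\xi_\op}=n_\ac'(0)-n_\op'(0)>0 .\qedhere
\]
\end{proof}

\section{Analysis of the fluctuations}\label{sec:fluct}

The initial data enter the nonlinear analysis only through the following condition.

\begin{assumption}[Small linear response]\label{ass}
The initial data are those of $\bar u:=U^c+w$, where $w$ solves the linear problem for $t\ge\frac12$. For some $\eps\le1$ and all $j\ge1$ we have
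\[
|w_0(j,t)|\le\eps\quad\text{for }\tfrac12\le t\le jz,\qquad|w_0(j,jz+\eta)|\le\eps j^{-3/2}\quad\text{for }|\eta|\le\tfrac14 .
\]
We set $w:=0$ for $t<\frac12$.
\end{assumption}

\begin{notation}[Trial paths]
Let $0<\delta\le\frac14$. A \emph{trial path} is a sequence $t_j=jz+\tau_j$ with $|\tau_j|\le\delta$ and $\tau_j=0$ for $j\le0$. Its \emph{trial solution} $u$ equals $\bar u$ for $t\le\frac34$ and solves \eqref{eq:lattice} with these prescribed times for $t\geq\frac12$. We write
\[
\theta_j:=\tau_j-\tau_{j-1},\qquad e_j(\eta):=u_0(j,jz+\eta)-U_0(\eta-\tau_j),\qquad\|x\|_J:=\sup_{j\le J}\jb j^{3/2}|x_j|,
\]
where $|e_j|$ means the maximum over $|\eta|\le\delta$.
\end{notation}

By \eqref{eq:energy}, the difference $u-\bar u$ grows polynomially in $\ell^2$. We apply \eqref{eq:bdry} to it, with $f=0$ and $\sigma=\chi_Iu_0-\chi_+\bar u_0$, and convolve with $L_+^{-1}$. This gives
\begin{equation}\label{eq:zeta}
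\zeta:=L_-*(\chi_Bu_0-\chi_-\bar u_0)=-L_+^{-1}*(\chi_Iu_0-\chi_+\bar u_0).
\end{equation}
The first expression vanishes for $\eta<-\delta$ and the second for $\eta>\delta$. So $\zeta$ is supported in the short intervals $\{j\}\times[jz-\delta,jz+\delta]$, $j\ge1$. Solving \eqref{eq:zeta} for the two brackets and adding them, we obtain the exact superposition formula
\begin{equation}\label{eq:super}
u_n=U^c_n+w_n+G_n*\zeta .
\end{equation}
Following \cite{HH18}, we split its source into the \emph{essential} part $\zeta_{\rm ess}:=\chi_B-\chi_-$ and the \emph{negligible} part $\zeta_{\rm neg}:=\zeta-\zeta_{\rm ess}$.

\subsection{Estimates near the tip}

\begin{lemma}[Waiting times and negligible fluctuations]\label{lem:tip}
For sufficiently small $\delta$, every trial path has the following properties.
\begin{enumerate}
\item If $u_0(j,t_j)=1$ for $1\le j\le J$, then $\|\theta\|_J\le C\eps$.
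\item We have $|\zeta_{\rm neg}(j,\cdot)|\le C(\eps+\|\theta\|_j)\,j^{-3/2}$ for all $j\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\step{A closed equation} By \eqref{eq:zeta} and \eqref{eq:UWH},
\[
L_-*(\chi_Bu_0)+L_+^{-1}*(\chi_Iu_0)=1+q,\qquad q:=L_-*(\chi_-w_0)+L_+^{-1}*(\chi_+w_0).
\]
For $|\eta|\le\delta$ these convolutions involve only values from the same strip. Lemma \ref{lem:decay} and Assumption \ref{ass} show that $q_j(\eta):=q(j,jz+\eta)$ is $O(\eps j^{-3/2})$. With $y_j(\eta):=u_0(j,jz+\eta)$, the equation reads
\begin{equation}\label{eq:closed}
y_j(\eta)+\sum_{m\ge0}\int_{\tau_{j-m}}^\eta K_m(\eta-s)\,y_{j-m}(s)\dd s=1+q_j(\eta).
\end{equation}
Let $\Psi_m(x):=\int_0^xK_m(s)U_0(x-s)\dd s$. Then \eqref{eq:UWH} says that $U_0+\sum_m\Psi_m=1$, and Lemma \ref{lem:decay} gives $\|\Psi'(x)-a\|_\calA\le C|x|$. We subtract the steady identity at $x=\eta-\tau_j$ from \eqref{eq:closed} and sum by parts:
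\[
e_j(\eta)+\sum_{m\ge0}\int_{\tau_{j-m}}^\eta K_m(\eta-s)\,e_{j-m}(s)\dd s+\sum_{l\ge0}\int_{\tau_{j-l-1}}^{\tau_{j-l}}\sum_{m>l}\Psi_m'(\eta-s)\dd s=q_j(\eta).
\]
Here $e_j$ and $\theta_j$ vanish for $j\le0$. Consequently,
\begin{equation}\label{eq:rec}
|e_j(\eta)+(b*\theta)_j|\le C\eps j^{-3/2}+C\delta\sum_{l\ge0}\jb l^{-3/2}\big(|e_{j-l}|+|\theta_{j-l}|\big).
\end{equation}

\step{Waiting times} Convolution with $\jb l^{-3/2}$ is bounded for $\|\cdot\|_J$, uniformly in $J$. For small $\delta$, \eqref{eq:rec} thus gives $\|e\|_J\le C(\eps+\|\theta\|_J)$. Under the hypothesis of item 1 we have $e_j(\tau_j)=0$ for $j\le J$. Proposition \ref{pro:spec} and \eqref{eq:rec} then yield
\[
\|\theta\|_J\le C\|b*\theta\|_J\le C\eps+C\delta\|\theta\|_J,
\]
and the last term can be absorbed.

\step{Negligible part} In the strip, $L_-*(\chi_Bu_0)$ is the left hand side of \eqref{eq:closed} with the first term multiplied by $\chi_B$ and with $K$ replaced by $\chi_-K$. For the steady crack delayed by $\tau_j$, this expression equals $\chi_B(j,\cdot)$ by \eqref{eq:UWH}. We subtract as before, with $\chi_-\Psi$ in place of $\Psi$, and bound $L_-*(\chi_Bu_0)-\chi_B$ by $C(\|e\|_j+\|\theta\|_j)j^{-3/2}$. Since $L_-*(\chi_-\bar u_0)=\chi_-(1+q)$, item 2 follows.
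\end{proof}

\subsection{Global estimates and the order of breaking}

From now on $\delta$ is fixed as in Lemma \ref{lem:tip}.

\begin{lemma}[Uniform bound for all fluctuations]\label{lem:global}
If $\sup_J\|\theta\|_J\le C\eps$, then $|\nabla(u-\bar u)|\le C\eps$ everywhere, and $|u_0-U^c_0|\le C\eps$ for $\eta\le\delta$.
\end{lemma}

\begin{proof}
We use \eqref{eq:super}. By Lemma \ref{lem:tip} we have $\|\zeta_{\rm neg}\|_{L^1}\le C\eps$, so the negligible part is controlled by the energy bound for $G$. Summation by parts turns the essential part into
\[
(G_n*\zeta_{\rm ess})(m,t)=-\sum_{l\ge1}\int_{\tau_{l-1}}^{\tau_l}\sum_{j\ge l}G_n(m-j,t-jz-s)\dd s .
\]
The claims follow from the first item of Lemma \ref{lem:sums}, from $\sum_l|\theta_l|\le C\eps$, and from Assumption \ref{ass}.
\end{proof}

\begin{proposition}[The bonds break one after another]\label{pro:order}
Let Assumption \ref{ass} hold with sufficiently small $\eps$. Then the solution of \eqref{eq:lattice}--\eqref{eq:rule} is global, its breaking times form a trial path, and \eqref{eq:times} holds with $|\tau_\infty|\le C\eps$.
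\end{proposition}

\begin{proof}
We argue by induction on $J\ge0$. Suppose that the first bonds to break are $1,\dots,J$, with $|\tau_j|\le\delta$ and $u_0(j,t_j)=1$. Extend these times to a trial path by setting $\tau_j:=\tau_J$ for $j>J$. Lemma \ref{lem:tip} gives $\|\theta\|_J\le C\eps$ and hence $|\tau_J|\le C\eps$. Lemma \ref{lem:global} therefore applies to the trial solution, with constants independent of $J$.

Let $\tilde u$ be the solution of \eqref{eq:lattice} in which all bonds $m>J$ stay intact. It equals the true solution until the next bond breaks. Up to time $(J+1)z+\delta$, it differs from the trial solution only through a bounded force that acts on one site from time $(J+1)z+\tau_J$ on. By \eqref{eq:energy}, for $m>J$ and $t\le(J+1)z+\delta$ we thus have
\[
|\tilde u_0(m,t)-U_0(t-mz)|\le C\eps+C\max\{t-(J+1)z,0\}^2 .
\]
We combine this with \eqref{eq:adm} and the local boundedness of $U_0''$. For a large constant $C_1$ and small $\eps$, all bonds $m>J+1$ stay uniformly below the threshold until time $(J+1)z+C_1\eps$. The value $\tilde u_0(J+1,t)$ stays above $-1$, is less than $1$ until $(J+1)z-C_1\eps$, and exceeds $1$ at $(J+1)z+C_1\eps$.

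Hence bond $J+1$ breaks next, and $|\tau_{J+1}|\le C_1\eps\le\delta$. This completes the induction, and \eqref{eq:times} follows from $|\theta_j|\le C\eps j^{-3/2}$.
\end{proof}

\section{Justification of the main results}\label{sec:just}

\subsection{Asymptotic stability}

\begin{proof}[Proof of Main result \ref{res:A}]
Existence of the steady crack is Proposition \ref{pro:steady}. By Lemma \ref{lem:local}, Assumption \ref{ass} holds with $C\eps$ in place of $\eps$, and $|\nabla w|\le C\eps$. The first two assertions thus follow from Proposition \ref{pro:order} and Lemma \ref{lem:global}.

For the third we evaluate \eqref{eq:super} with $n=0$ at $(j,jz+\eta)$ and let $j\to\infty$. The terms $w_0$ and $G_0*\zeta_{\rm neg}$ tend to zero. By \eqref{eq:decay} and dominated convergence, the essential part tends to $-\int_0^{\tau_\infty}U_0'(\eta-s)\dd s$. Hence $u_0(j,jz+\eta)\to U_0(\eta-\tau_\infty)$.

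Since $\nabla u$ and $\ddot u$ are bounded, the functions $u_n(j,t_j+\cdot)$ are precompact for locally uniform convergence. Equation \eqref{eq:lattice} expresses row $n+1$ through the rows below it, so the limits are identified by induction on $n$.
\end{proof}

\subsection{Passage to the Griffith criterion}

The perturbation $\alpha U^{c_0}-U^c$ is not localized, so Lemma \ref{lem:local} does not apply to it. Instead we arrest both steady cracks smoothly and match the static forces that they leave on the crack line.

\begin{proof}[Proof of Main result \ref{res:B}]
By Proposition \ref{pro:spec}, equation \eqref{eq:select} determines $c$, and $c\to c_0$ as $\alpha\to1$. Let $w$ solve the linear problem for the speed $c$ with the initial data of $\alpha U^{c_0}-U^c$. By linearity, Lemma \ref{lem:local} and Proposition \ref{pro:order}, it suffices to show that $w$ satisfies Assumption \ref{ass} with $\eps\to0$ as $\alpha\to1$.

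\step{Arrested cracks} For a smooth step $h$ we define
\[
Y^{c,h}_n(m,t):=U^c_n(m,t)-\sum_jh_j\int_{-\infty}^{t-jz}G_n(m-j,s)\dd s,\qquad\varrho^c_m:=\delta_m^0-\int_\R(\chi_+G_0)(m,t)\dd t .
\]
Thus $\varrho^c$ is the time integral of $L_+$. Integrating the equation for $G$ shows that $Y=Y^{c,h}$ solves $\ddot Y=\Delta Y-2\delta_n^0\sigma$ with
\begin{equation}\label{eq:arrest}
\sigma=Y_0\quad\text{for }\eta<0,\qquad\sigma=(\varrho^c*h)_m\quad\text{for }\eta>0 .
\end{equation}
Moreover, $\dot Y_0=P_h$, $Y_0(m,mz)=(\varrho^c*h)_m+1-h_m$, and $Y_0(m,-\infty)=0$. Lemma \ref{lem:sums} therefore gives
\begin{equation}\label{eq:Y}
Y_0=(\varrho^c*h)_m+O(\jb m^{-\infty})\quad\text{for }m\geq0,\ |\eta|\le d_*m+1,\qquad|Y_0|\le C\jb\eta^{-1/4}\quad\text{for }\eta<0 .
\end{equation}

\step{Matching the static forces} The series $\sum_m\varrho^c_me^{-ms}$ with $s=\la z$ is the value of $L_+$ at $\nu=i\la$. By Lemma \ref{lem:factors} it equals $s^{1/2}\Lambda_c(s)$. Here $\Lambda_c$ is analytic near $0$ and depends continuously on $c$, with $\Lambda_c(0)>0$ and
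\[
\Lambda_c(0)^2=\frac{e^{2r_+(0,0)}}{z-1}=\tfrac14\mathcal F(c).
\]
So \eqref{eq:select} says precisely that $\alpha\Lambda_{c_0}(0)=\Lambda_c(0)$.

Fix a smooth step $h$ whose increments have sufficiently narrow Fourier support. Multiplying their Fourier transform by $\alpha\Lambda_{c_0}/\Lambda_c$ preserves their sum and hence defines another smooth step $\tilde h$. It satisfies
\begin{equation}\label{eq:match}
\varrho^c*\tilde h=\alpha\,\varrho^{c_0}*h,
\end{equation}
because both sides have the same increments and vanish at $-\infty$. As $\alpha\to1$, the increments of $\tilde h$ satisfy uniform decay bounds and converge to those of $h$.

\step{An approximate linear response} Let $Z:=\alpha Y^{c_0,h}-Y^{c,\tilde h}$. The fields $U^c$ and $G$ and their time derivatives depend continuously on $c$, locally uniformly in $(m,n,t)$. Hence $Z\to0$ locally uniformly.

By \eqref{eq:Y} and \eqref{eq:match}, $Z_0$ decays rapidly in the cone $m\geq0$, $|\eta|\le\frac12d_*m+1$. Ahead of this cone it is $O(\jb m^{-1/4})$. Both bounds are uniform for $\alpha$ near $1$. Therefore $Z$ satisfies the two inequalities in Assumption \ref{ass} with $\eps\to0$.

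\step{The remainder} By \eqref{eq:arrest} and \eqref{eq:match}, for $t\ge\frac12$ the field $Z$ solves the linear problem up to a force on row $0$. This force is supported between the lines $t=m/c$ and $t=m/c_0$, and by \eqref{eq:Y} it decays rapidly in $m$. Its weighted $L^1$-norm is thus $O(|c-c_0|)$.

At $t=\frac12$, the field $w-Z$ is the difference of the two sums over $j\le0$ in the definition of the arrested cracks. The weights $h_j$ and $\tilde h_j$ decay rapidly as $j\to-\infty$, and $|G|+|\dot G|\le C\min\{\jb t,e^{Ct-|m|-n}\}$. Hence the initial data of $w-Z$ decay rapidly in $(m,n)$, uniformly in $\alpha$. They also tend to zero pointwise, so $\|w-Z\|_\ini\to0$. Applying Lemma \ref{lem:local} to $w-Z$ completes the proof.
\end{proof}

\end{document}
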